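\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\T}{\mathsf T}
\newcommand{\A}{\mathsf A}
\newcommand{\sa}{\mathsf a}
\newcommand{\cc}{\mathsf c}
\newcommand{\fin}{f_{\mathrm{in}}}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\begin{document}
\title{Stability of vacuum for the Landau equation with polynomial weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

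\begin{abstract}
We consider the spatially inhomogeneous Landau equation on $\R^3$ with $\gamma>-2$, a range that contains all hard potentials. We prove that every measurable datum with $0\le \fin\le\eps\jap{x-v}^{-m}$, $m>\gamma+5$, has a global solution that scatters. The condition on $m$ is optimal. For data that are small in a polynomially weighted $H^8$ space, the solution is unique and obeys the bounds of free transport. The proof also gives local well-posedness for large data with polynomial weights and no lower bound on the density. Finally, uniqueness does not extend to H\"older data: for every $\mu<1$ there are arbitrarily small, compactly supported $C^\mu$ data with two global classical solutions.
\end{abstract}
\maketitle

\section{Introduction}
The Landau equation for a density $f(t,x,v)\ge0$, with $t\ge0$ and $x,v\in\R^3$, reads
\begin{equation}\label{e.landau}
\partial_tf+v\cdot\nabla_xf=Q(f,f),\qquad Q(g,f)=\bar a[g]:D_v^2f+\bar c[g]f .
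\end{equation}
The coefficients are convolutions in $v$:
\[
\bar a[g]=a*g,\qquad a(z)=|z|^\gamma\big(|z|^2I-z\otimes z\big),\qquad \bar c[g]=2(\gamma+3)|\cdot|^\gamma*g .
\]
Throughout, $\gamma>-2$. The Maxwellian and hard potentials are $\gamma\in[0,1]$.

Chaturvedi \cite{Ch20} proved global existence and uniqueness for $\gamma\in[0,1)$ when $e^{2d_0\jap v}\fin$ is small in a weighted $H^{10}$ space. Our first result removes all the derivatives and the exponential weight. We write $f^\sharp(t,x,v)=f(t,x+tv,v)$. The notions of solution are defined in Section~\ref{s.notation}.

\begin{theorem}\label{t.exist}
Let $\gamma>-2$ and $m>\gamma+5$. There is $\eps_0=\eps_0(\gamma,m)>0$ such that, if $\fin$ is measurable and
\[
0\le\fin\le\eps\jap{x-v}^{-m},\qquad \eps\le\eps_0,
\]
then \eqref{e.landau} has a global weak solution with datum $\fin$ and
\begin{equation}\label{e.bound}
0\le f(t,x,v)\le2\eps\jap{x-(1+t)v}^{-m}.
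\end{equation}
As $t\to\infty$, $f^\sharp(t)$ converges weakly-$*$ to a limit $f^\sharp_\infty$.

Suppose also that $m>5$ and that $\fin$ is bounded below by a positive constant on some ball of $\R^6$. Then $f$ is positive and classical for $t>0$, and $f^\sharp(t)\to f_\infty^\sharp$ in $L^p_{\rm loc}$ for all $p<\infty$. If in addition $\fin$ is continuous, then $f$ is continuous up to $t=0$.
\end{theorem}

The range of $m$ cannot be enlarged, because $\bar a[\jap{x-\cdot}^{-m}]$ is infinite for $m\le\gamma+5$.

The second result is well-posedness with polynomial weights. Put $Y=(1+t)\nabla_x+\nabla_v$ and
\[
\|f\|_{E(t)}=\sum_{|\alpha|+|\beta|\le8}(1+t)^{-|\beta|}\big\|\jap{x-(1+t)v}^{\ell-q(|\alpha|+|\beta|)}Y^\alpha\partial_v^\beta f(t)\big\|_{L^2_{x,v}} .
\]

\begin{theorem}\label{t.wp}
Let $\gamma>-2$. There are $q$ and $\ell_0$, depending only on $\gamma$, such that for each $\ell\ge\ell_0$ the following holds with constants $\eps_0,C$ depending on $\gamma,\ell$. If $\fin\ge0$ and $\|\fin\|_{E(0)}\le\eps\le\eps_0$, then \eqref{e.landau} has a unique global regular solution, and for all $t\ge0$
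\[
\|f\|_{E(t)}\le C\eps,\qquad \|f^\sharp(t)-f^\sharp_\infty\|_{L^\infty}\le C\eps^2(1+t)^{-2-\gamma}.
\]
\end{theorem}

Each $\partial_v$ costs one power of $t$, as for free transport; in \cite{Ch20} it costs $t^{1+\delta}$. The rate $t^{-2-\gamma}$ is sharp (Remark~\ref{r.rate}).

It is natural to ask for uniqueness in the whole class of Theorem~\ref{t.exist}. This is false. For compactly supported data the threshold lies between one and two derivatives.

\begin{theorem}\label{t.sharp}
\leavevmode
\begin{enumerate}
\item[(i)] Let $-2<\gamma\le1$ and $d_0>0$. If $\fin\ge0$ and $\sum_{|\alpha|\le2}\|e^{d_0\jap{x-v}}\partial^\alpha\fin\|_{L^\infty}$ is small enough, then \eqref{e.landau} has a unique global regular solution.
\item[(ii)] Let $\gamma>-2$, $0<\mu<1$, $m>\max\{5,\gamma+5\}$ and $\eps>0$. There is a compactly supported $\fin\ge0$ with $\|\fin\|_{C^\mu}\le\eps$ for which \eqref{e.landau} has two different global regular solutions. Both are positive for $t>0$ and satisfy \eqref{e.bound}.
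\end{enumerate}
\end{theorem}

The same proofs apply to the local problem.

\begin{corollary}\label{c.local}
Let $\gamma>-2$, and let $q,\ell$ be as in Theorem~\ref{t.wp}. If $\fin\ge0$ and
\[
\sum_{|\alpha|\le8}\|\jap v^{\ell-q|\alpha|}\partial^\alpha\fin\|_{L^2}<\infty,
\]
then on some interval $[0,T]$ equation \eqref{e.landau} has a solution for which this norm stays bounded. It is unique among non-negative classical solutions that are continuous up to $t=0$ and are $O(\jap v^{-m})$ for some $m>\gamma+5$. For compactly supported $C^\mu$ data with $\mu<1$, uniqueness in this class can fail, however large $m$ is.
\end{corollary}

\begin{remark}
The data of \cite{Ch20} satisfy the hypothesis of Theorem~\ref{t.exist}, by Sobolev embedding. By Lemma~\ref{l.ws}, the solution built there is the only regular one. We have not optimized $q$ and $\ell_0$, so Theorem~\ref{t.wp} asks for a higher power of $\jap{x-v}$ than \cite{Ch20} does. We do not decide uniqueness between $C^\mu$ and $C^{1,1}$, and we prove nothing for $\gamma\le-2$.
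\end{remark}

\subsection{Related works}
\begin{enumerate}
\item \textbf{Stability of vacuum.} The subject starts with Illner and Shinbrot \cite{IS} for the cutoff Boltzmann equation. For the Landau equation, Luk \cite{Luk} treated $\gamma\in(-2,0)$ and Chaturvedi \cite{Ch20} treated $\gamma\in[0,1)$. Both need smooth data and Gaussian or exponential weights. For $\gamma\in[-3,-2]$ collisions are no longer perturbative. In that range Li \cite{Li} recently proved global existence for a class of data that are analytic in $v$ and Gaussian in $x$.
\item \textbf{Local theory.} For soft potentials, Henderson, Snelson and Tarfulea \cite{HST} constructed solutions from bounded, polynomially decaying data. For hard potentials, the results of Chaturvedi \cite{Ch19} and of Snelson and Taylor \cite{ST} use exponential or stretched exponential weights. Golding, Henderson and Silvestre \cite{GHS} proved an a priori bound for $\|\jap v^mf\|_{L^\infty}$ when $m>\gamma+5$. They observed that no well-posedness theory with polynomial weights was available for hard potentials, and suggested that their estimate could lead to one. Corollary~\ref{c.local} provides such a theory. For the Boltzmann equation, see the conditional result \cite{LLX}.
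\item \textbf{Uniqueness for rough data.} Uniqueness is known for H\"older data without vacuum regions \cite{HST,ST}. For soft potentials Wang \cite{Wang} reduced the regularity to uniform continuity, again without vacuum. Uniqueness with no extra assumption is listed as open in \cite{HST}. Corollary~\ref{c.local} shows that it fails for $\gamma>-2$. Non-uniqueness of renormalized solutions of the hard-sphere Boltzmann equation is the subject of the recent preprint \cite{OAI}.
\end{enumerate}

\subsection{Proof strategy}
\begin{enumerate}
\item \textbf{Infinite time becomes finite time.} A projective change of variables maps \eqref{e.landau} to the same equation on $0\le t<1$, with collision rate $(1-t)^{1+\gamma}$. This rate is integrable exactly when $\gamma>-2$. The transformation is classical; see \cite{Serre}, and the closely related leaf identity in \cite{Li}. In the new variables the barrier estimate of \cite{GHS} gives \eqref{e.bound}. Regularity follows the scheme of \cite{HST}.
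\item \textbf{Moment loss and the filling of vacuum.} In energy estimates, the first two derivatives of $\bar a$ grow like $\jap v^{\gamma+2}$. In \cite{Ch19,Ch20} a decreasing exponential weight absorbs this loss. Where the density is at least a negative power of $\jap v$, we absorb it with the dissipation of lower derivatives. Where the density is smaller, we show that those derivatives of $\bar a$ are small. The reason is that a non-negative solution cannot vanish at a point $(t,x)$, $t>0$, for all $v$ and only to second order in $x$: it would have been negative slightly earlier.
\item \textbf{A chain of collisions.} The datum in Theorem~\ref{t.sharp}(ii) is a sum of thin, cold beams. At time $2^{-n}$, beam $n+1$ narrowly misses beam $n$. If beam $n+1$ was scattered earlier, part of it hits beam $n$ and scatters it in turn. In one solution no beam is hit, and in the other all are. The picture resembles Lanford's example of indeterminism for infinitely many hard spheres \cite{Lan}.
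\end{enumerate}

\subsection{Paper organization}
Section~\ref{s.notation} fixes notation and changes variables. Section~\ref{s.coef} contains the coefficient bounds and comparison arguments. Theorem~\ref{t.exist} is proved in Section~\ref{s.exist}. Sections~\ref{s.boot} and~\ref{s.energy} prove Theorems~\ref{t.wp} and~\ref{t.sharp}(i). Section~\ref{s.non} proves Theorem~\ref{t.sharp}(ii) and Corollary~\ref{c.local}.

\section{Notations and spaces}\label{s.notation}
\textbf{Conventions.} We write $\jap v=(1+|v|^2)^{1/2}$, $\T=\partial_t+v\cdot\nabla_x$ and $z=v-v_*$. The symbol $\partial^\alpha$ is a derivative in $(x,v)$. For a symmetric matrix $B$, $|B|$ is the operator norm and $B(\xi,\xi)=\xi\cdot B\xi$. With $\bar b=\nabla_v\cdot\bar a=-2(|z|^\gamma z)*g$ we have $\nabla_v\cdot\bar b=-\bar c$, and
\begin{equation}\label{e.div}
Q(g,f)=\nabla_v\cdot(\bar a\nabla_vf-\bar bf)=D_v^2:(\bar af)-2\nabla_v\cdot(\bar bf).
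\end{equation}

\textbf{Solutions.} A \emph{weak solution} is a function $f\ge0$ that satisfies the Cauchy problem in distributions, with $Q$ in the last form of \eqref{e.div}. We require $\jap{x-(1+t)v}^mf$ to be bounded on bounded time intervals for some $m>\gamma+5$. A weak solution is \emph{classical} if $f$, $\nabla_vf$, $D_v^2f$ and $\T f$ are continuous for $t>0$. It is \emph{regular} if it is classical and continuous up to $t=0$.

\textbf{Change of variables.} Put
\[
\tilde t=\frac t{1+t},\qquad \tilde x=\frac x{1+t},\qquad \tilde v=(1+t)v-x,\qquad \tilde f(\tilde t,\tilde x,\tilde v)=f(t,x,v).
\]
Then $\T\tilde t=(1+t)^{-2}$, $\T\tilde x=(1+t)^{-2}\tilde v$ and $\T\tilde v=0$. By homogeneity, $Q(f,f)=(1+t)^{-3-\gamma}Q(\tilde f,\tilde f)$. Moreover
\[
d\tilde x\,d\tilde v=dx\,dv,\qquad\nabla_{\tilde x}=Y,\qquad\nabla_{\tilde v}=(1+t)^{-1}\nabla_v,\qquad f^\sharp(t,x,v)=\tilde f^\sharp(\tilde t,x,v-x).
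\]
\emph{From now on we drop the tildes.} Equation \eqref{e.landau} becomes
\begin{equation}\label{e.main}
\T f=\kappa(t)\,Q(f,f),\qquad \kappa(t)=(1-t)^{1+\gamma},\qquad 0\le t<1,
\end{equation}
and the weight in all the theorems becomes $\jap v$. Note that $\int_0^1\kappa<\infty$.

\section{Estimates for the coefficients}\label{s.coef}
For $j\ge1$ let $\chi_j(v)=\jap{v/j}^{-\gamma-3}$. The bound \eqref{e.barrier} below is a linear form of the estimate of \cite{GHS}.

\begin{lemma}\label{l.coef}
Let $m>\gamma+5$, $k>\gamma+3$ and $0\le g\le\jap v^{-m}$. Put $\omega=\chi_j\jap v^{2k}$. With $C=C(\gamma,m,k)$,
\begin{gather}
|\bar a|\le C\jap v^{\gamma+2},\qquad|\bar b|\le C\jap v^{\gamma+1},\qquad0\le\bar c\le C\jap v^\gamma,\label{e.crude}\\
Q(g,\jap v^{-k})\le C\jap v^{-k},\label{e.barrier}\\
\tfrac12D_v^2:(\omega\bar a)+\omega\bar c\le C\omega.\label{e.povzner}
\end{gather}
If also $m>5$, then $\bar a\le C\mathsf M$, where $\mathsf M(\xi,\xi)=\jap v^\gamma(|\xi|^2+|v\times\xi|^2)$.
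\end{lemma}
\begin{proof}
The bounds \eqref{e.crude} follow by integrating the kernels. The last claim follows from $a(z)(\xi,\xi)=|z|^\gamma|z\times\xi|^2$ and $|z\times\xi|\le|v\times\xi|+|v_*||\xi|$.

We have $\nabla\omega=\beta\omega\jap v^{-2}v$ and $D^2\omega=\omega(\beta\jap v^{-2}I+\beta'\jap v^{-4}v\otimes v)$. Here $2k-\gamma-3\le\beta\le2k$ and $|\beta'|\le C$, uniformly in $j$. Divide the left sides of \eqref{e.barrier} and \eqref{e.povzner} by $\jap v^{-k}$ and by $\omega$. The results are $\int|z|^\gamma B_ig(v_*)\,dv_*$, where
\begin{align*}
B_1&=2(\gamma+3)-2k\frac{|z|^2}{\jap v^2}+k(k+2)\frac{|v\times v_*|^2}{\jap v^4},\\
B_2&=\gamma+3+\beta\frac{|z|^2-2z\cdot v}{\jap v^2}+\frac{\beta'}2\frac{|v\times v_*|^2}{\jap v^4}.
\end{align*}
On the set $\{|v|\ge1/\delta,\ |v_*|\le\delta|v|\}$ they equal $2(\gamma+3-k)+O(\delta)$ and $\gamma+3-\beta+O(\delta)$. Both are negative for small $\delta$. Off this set, $\jap{v_*}\ge c\jap z$ and $B_i\le C\jap z^2$. The integrals are therefore at most $C\int|z|^\gamma\jap z^{2-m}dz<\infty$.
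\end{proof}

Let $0\le g\le C\jap v^{-m}$ with $m>\gamma+5$, and let $\chi$ be $1$ or $\chi_j$. We write
\[
\sa=\chi\bar a[g],\qquad\A=\kappa\sa,\qquad\cc=\kappa\chi\bar c[g],\qquad\mathcal P=\T-\A:D_v^2-\cc .
\]

\begin{lemma}\label{l.comp}
Let $u$ be continuous on $[t_0,t_1]\times\R^6$, with $\nabla_vu,D_v^2u,\T u$ continuous for $t>t_0$.
\begin{enumerate}
\item[(i)] If $\mathcal Pu\le0$, $u(t_0)\le0$, and $u\le C\jap v^{-k}$ for some $k>\gamma+3$, then $u\le0$.
\item[(ii)] Let $u\ge0$, $\mathcal Pu=0$, and $u(t_0)\ge\delta$ on $B_\rho(x_0)\times B_R(v_0)$. If $|\sa|\le C_0$ for $|v-v_0|\le R$, then
\[
u\ge\delta\Big(1-\frac{|v-v_0|^2}{R^2}-\frac{|x-x_0-(t-t_0)v|^2}{\rho^2}-6C_0\Big(\frac1{R^2}+\frac{(t_1-t_0)^2}{\rho^2}\Big)\int_{t_0}^t\kappa\Big).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Take $\gamma+3<k'<k$ and $\eta>0$. By \eqref{e.barrier}, $u-\eta\jap v^{-k'}\exp(C\int_{t_0}^t\kappa)$ is a subsolution, and it is negative for large $|v|$. For bounded $|v|$ the coefficients are bounded, so the usual maximum principle applies. Let $\eta\to0$.

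(ii) The set where the right side is non-negative is compact. There it is a subsolution of $\T-\A:D_v^2$. Since $\cc\ge0$, $u$ is a supersolution.
\end{proof}

\begin{lemma}\label{l.ws}
Let $f,f'$ be regular solutions of \eqref{e.main} with the same datum. If $\jap v^{2\gamma+8}(f'+|D_v^2f'|)$ is bounded on $(0,t_1]\times\R^6$, then $f=f'$ on $[0,t_1]$.
\end{lemma}
\begin{proof}
Choose $m\in(\gamma+5,\gamma+6]$ with $\jap v^mf$ bounded. Let $u=f-f'$, and let $N$ be the supremum of $\jap v^m|u|$ on $[0,\tau]$. With $g=f$ and $\chi=1$ we have $\mathcal Pu=\kappa Q(u,f')$. By \eqref{e.crude}, $|\mathcal Pu|\le CN\jap v^{-m}$. Lemma~\ref{l.comp}(i) and \eqref{e.barrier} give $N\le C\tau N$. So $u=0$ on a short interval, and we iterate.
\end{proof}

\section{Existence}\label{s.exist}
We use the following published results.
\begin{enumerate}
\item[(R1)] (Ole\u\i nik; see \cite[\S3.2]{SV}.) Consider $\partial_tu=a:D^2u+b\cdot\nabla u+cu$ with $a\ge0$. If the coefficients and the datum are smooth with all derivatives bounded, there is a unique solution with the same property.
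\item[(R2)] (Velocity averaging \cite{DLM}.) Suppose $u^j$ and $h^j_\beta$ are bounded in $L^2_{\rm loc}$ and $\T u^j=\sum_{|\beta|\le2}\partial_v^\beta h_\beta^j$. Then $\int u^j\phi\,dv$ is precompact in $L^2_{\rm loc}$ for each $\phi\in C_c^\infty(\R^3)$.
\item[(R3)] (\cite{GIMV}.) Bounded solutions of $\T u=\nabla_v\cdot(B\nabla_vu)+b\cdot\nabla_vu+S$, with $B$ uniformly elliptic and $B,b,S$ bounded, obey an interior H\"older estimate. The exponent and the constant depend only on these bounds.
\item[(R4)] (\cite{HS,IM}.) If $\T u=B:D_v^2u+S$, with $B$ uniformly elliptic and $B,S$ H\"older continuous, then $D_v^2u$ and $\T u$ obey interior H\"older estimates.
\end{enumerate}

\subsection{Approximate solutions}
Let $\varrho_j$ be a smooth probability density supported in $\{e^{-j}\le t\le2e^{-j},\ |x|+|v|\le e^{-j}\}$. Let $f^j(0)\in C_c^\infty$ be obtained from $\fin$ by mollification and truncation, and put $f^j(t)=f^j(0)$ for $t<0$. We solve
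\begin{equation}\label{e.approx}
\T f^j=\kappa\chi_jQ(g^j,f^j),\qquad g^j=\varrho_j*f^j .
\end{equation}
On successive intervals of length $e^{-j}$ this equation is linear. In the variables $(x-tv,v)$ its coefficients and their derivatives are bounded, so (R1) applies. Conjugating by weights shows that $f^j$ and its derivatives decay faster than any power of $\jap{(x,v)}$ and any exponential of $\jap v$.

For large $j$ we have $0\le f^j(0)\le\frac32\eps\jap v^{-m}$. If $0\le f^j\le2\eps\jap v^{-m}$ up to some time, then $0\le g^j\le3\eps\jap v^{-m}$ on the next interval. By \eqref{e.barrier} and Lemma~\ref{l.comp}(i),
\begin{equation}\label{e.unif}
0\le f^j\le\tfrac32\eps\jap v^{-m}\exp\Big(C\eps\int_0^t\kappa\Big)\le2\eps\jap v^{-m}
\end{equation}
on that interval too, if $\eps_0$ is small. Hence \eqref{e.unif} holds on $[0,1)$.

\subsection{Compactness}
\begin{proposition}\label{p.comp}
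Let $f^j$ be the solutions of \eqref{e.approx}, or regular solutions of \eqref{e.main} given by Theorem~\ref{t.exist}. In the second case put $g^j=f^j$ and $\chi_j=1$. Assume $0\le f^j\le2\eps\jap v^{-m}$ and $f^j(0)\to\fin$ in $L^1_{\rm loc}$.
\begin{enumerate}
\item[(i)] A subsequence converges weakly-$*$ to a weak solution $f$ of \eqref{e.main}.
\item[(ii)] Suppose $m>5$ and $f^j(0)\ge\delta>0$ on a fixed ball. Then $f$ is positive and classical, and the convergence is locally uniform for $0<t<1$.
\item[(iii)] If moreover $f^j(0)\to\fin$ locally uniformly, then $f$ is regular.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) By \eqref{e.div}, (R2) and the uniform decay, $\bar a[g^j]$ and $\bar b[g^j]$ converge strongly in $L^2_{\rm loc}$ along a subsequence. We may therefore pass to the limit in the weak formulation.

(ii) Let $\underline f(\zeta)=\liminf_{j\to\infty,\,\zeta'\to\zeta}f^j(\zeta')$ for $\zeta=(t,x,v)$. Let $U$ be the open set of $(t,x)\in(0,1)\times\R^3$ at which $\underline f(t,x,\cdot)\not\equiv0$.

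\step{Regularity over $U$.} Near a point of $U$, the functions $g^j$ are bounded below on a fixed velocity ball. With Lemma~\ref{l.coef}, this gives $c\mathsf M\le\bar a[g^j]\le C\mathsf M$ for all $v$. We now use the change of variables of \cite{CSS}. Around a velocity $v_1$, apply a Galilean shift, the linear map $(\chi_j\mathsf M)(v_1)^{1/2}$ in $x$ and $v$, and a kinetic dilation by $c\jap{v_1}^{-C}$. The new equation satisfies the hypotheses of (R3) uniformly in $v_1$ and $j$.

Hence $f^j$ is H\"older continuous with a fixed exponent, and its seminorm near $v_1$ is at most $C\jap{v_1}^C$. Interpolating with the decay gives a H\"older bound with weight $\jap v^{m'}$, for some $m'>\gamma+5$. So $\bar a[g^j]$ and $\bar c[g^j]$ are locally H\"older, uniformly in $j$. By (R4), $f^j\to f$ locally uniformly on $U\times\R^3$, and $f$ is classical there. By Hopf's lemma, a zero of $f$ propagates along the directions of diffusion \cite{Bony}, that is, to all $v$ at the same $(t,x)$. Thus $\underline f=f>0$ on $U\times\R^3$.

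\step{The set $U$ is everything.} Let $(t,x)\notin U$, $v\in\R^3$, and let $\tau$ be small. We claim that $(t-\tau,x')\notin U$ for some $x'$ with $|x'-x+\tau v|\le\rho:=C\tau^{3/2}$. Otherwise, for large $j$, the $f^j(t-\tau)$ are uniformly bounded below on $B_\rho(x-\tau v)\times B_1(v)$. Lemma~\ref{l.comp}(ii) then gives $\underline f(t,x,v)>0$, which is false.

Iterate the claim and let $\tau\to0$. This shows that $(t',x-(t-t')v)\notin U$ for $0<t'<t$. Since $v$ is arbitrary, $U$ contains no point with time below $t$. This contradicts Lemma~\ref{l.comp}(ii) applied at time $0$.

(iii) On a unit ball around $\zeta_0=(x_0,v_0)$, compare $f^j$ with $\fin(\zeta_0)\pm(\eta+C_\eta|(x,v)-\zeta_0|^2+C'_\eta t)$. Then let $j\to\infty$ and $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.exist}]
Only scattering remains. By \eqref{e.div}, for $\phi\in C_c^\infty$ we have $|\frac d{dt}\iint f^\sharp\phi|\le C_\phi\eps^2\kappa(t)$. So $f^\sharp(t)$ has a weak-$*$ limit as $t\to1$.

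Let $f$ be positive and classical, and fix a compact set in $\R^6$. Lemma~\ref{l.comp}(ii), with $R=\rho=1$ and $t_0$ close to $1$, bounds $f$ below on this set for $t_0\le t<1$. Hence $\bar a[f]\ge cI$ there, and the local energy identity gives $\sqrt\kappa\,\nabla_vf\in L^2$ up to $t=1$, locally in $(x,v)$. For $\phi\in C_c^\infty(\R^6)$ and $u=\phi f$ we obtain
\[
\T u=\sqrt\kappa\,\nabla_v\cdot J+J_0,\qquad J,\ \sqrt\kappa\,\nabla_vu\in L^2_{t,x,v},\qquad J_0\in L^1_tL^2_{x,v}.
\]
Let $u_\eta$ be $u$ mollified at scale $\eta$ in $x$ and $\eta^2$ in $v$. The commutator of this mollification with $\T$ is $O(\eta)$ on $L^2$. The energy identity for $u_\eta-u_{\eta'}$ shows that $u_\eta$ is Cauchy in $C([t_0,1];L^2)$. So $f^\sharp(t)$ converges in $L^2_{\rm loc}$. Being bounded, it converges in $L^p_{\rm loc}$ for all $p<\infty$.
\end{proof}

\section{Bootstrap assumption and the filling of vacuum}\label{s.boot}
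In this section and the next, $f=f^j$ and $g=g^j$ solve \eqref{e.approx}, and $\chi=\chi_j$. The bootstrap assumption is
\begin{equation}\label{e.boot}
|\partial^\alpha f|\le\jap v^{-m_1}\qquad\text{for }|\alpha|\le4,\quad0\le t\le t_0,
\end{equation}
where $m_1=m_1(\gamma)$ is large. By the equation, for $|\alpha|\le2$ and $t\le\min\{t_0,1-\sigma\}$,
\begin{equation}\label{e.lip}
|\partial_t\partial^\alpha f|+e^j|\partial^\alpha(g-f)|\le C\sigma^{-1}\jap v^{\gamma+3-m_1}.
\end{equation}

\begin{lemma}\label{l.fill}
There are $m_1$, $p$ and $\sigma_0>0$, depending only on $\gamma$, with the following property. Assume \eqref{e.boot} and
\[
\sigma\le\sigma_0,\qquad\sigma\le t_0\le1-\sigma,\qquad e^{-j}\le\sigma^p,\qquad\sup_vf(t_0,x_0,v)\le\sigma^p .
\]
Then $|\partial^\alpha f(t_0,x_0,v)|\le\sigma$ for all $v$ and $|\alpha|\le2$.
\end{lemma}
\begin{proof}
Let $h=\sigma^{p/48}$. We write $O^*(X)$ for a quantity bounded by $\sigma^{-C}\jap v^CX$, where $C$ depends on $\gamma$ but not on $p$ or $m_1$. When the quantity contains $f$, $g$ or one of their derivatives as a factor, the bound has an additional factor $\jap v^{-m_1/2}$. We take $m_1$ so large that all velocity integrals below converge.

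Let $H(v)=D_x^2f(t_0,x_0,v)$. Taylor's formula in $x$, the sign $f\ge0$, and interpolation in $v$ give, at $(t_0,x_0)$,
\begin{equation}\label{e.jet}
f,\ \nabla_vf,\ D_v^2f,\ \nabla_xf,\ \nabla_x\nabla_vf=O^*(h^6),\qquad H\ge-O^*(h^6).
\end{equation}
It remains to bound $H$. Suppose that $|H(v_0)|>\sigma$. Then $|v_0|\le\sigma^{-1}$ by \eqref{e.boot}.

\step{Step 1: expansion of $f$.} Let $t_0-h\le t\le t_0$, $d=h+|x-x_0|$, and $\mathcal Q=\kappa\chi Q(g,f)$. By \eqref{e.boot} and \eqref{e.lip}, the five quantities in \eqref{e.jet} are $O^*(d)$ at $(t,x)$. The same is true for $g$. Since $\mathcal Q$ is bilinear, $\mathcal Q=O^*(d^2)$. Integrating along characteristics,
\begin{equation}\label{e.exp}
f,\ g=\tfrac12H(v)(y,y)+O^*(d^3),\qquad y=x-x_0+(t_0-t)v .
\end{equation}

\step{Step 2: expansion of $D_v^2f$.} By \eqref{e.exp}, $\partial_v^\beta\bar a[g]=O^*(d^2)$ for $|\beta|\le2$; here we put the derivatives on the kernel. Leibniz's rule gives
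\[
D_v^2\mathcal Q=O^*(d^2),\qquad\nabla_x\nabla_v\mathcal Q=O^*(d),\qquad D_x^2\mathcal Q=O^*(1).
\]
For $0\le r\le h$ we have
\[
f(t_0-r,x,v)=f(t_0,x+rv,v)-\int_0^r\mathcal Q(t_0-r+r',x+r'v,v)\,dr'.
\]
Differentiate twice in $v$, and evaluate at $\zeta_r=(t_0-r,x_0-rv_0,v_0)$. Using \eqref{e.jet}, we get
\[
D_v^2f(\zeta_r)=r^2H(v_0)+O^*(h^3).
\]

\step{Step 3: the collision term is positive.} With $z=v_0-v_*$, formula \eqref{e.exp} gives
\[
g(t_0-r,x_0-rv_0,v_*)=\tfrac12r^2H(v_*)(z,z)+O^*(h^3),\qquad f(\zeta_r)=O^*(h^3).
\]
Therefore
\[
\mathcal Q(\zeta_r)=\tfrac12\kappa\chi\,r^4I+O^*(h^5),\qquad I=\int\big(a(z):H(v_0)\big)\,H(v_*)(z,z)\,dv_* .
\]
By \eqref{e.jet}, the negative part of the integrand contributes $O^*(h^6)$. Also $H(v_0)\ge\sigma e\otimes e-O^*(h^6)$ for some unit vector $e$. Consider those $z$ with $c\sigma/2\le|z|\le c\sigma$ whose angle with $e$ lies in $[\pi/6,\pi/3]$. Since $H$ is Lipschitz, the two factors of the integrand are there at least $c'\sigma|z|^{\gamma+2}$ and $c'\sigma|z|^2$. Hence $I\ge c''\sigma^{\gamma+9}$ if $p$ is large.

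Finally, $\kappa\chi\ge\sigma^C$ at $\zeta_r$. So
\[
0\le f(\zeta_h)=f(\zeta_0)-\int_0^h\mathcal Q(\zeta_r)\,dr\le h^{48}-\sigma^Ch^5+\sigma^{-C}h^6 .
\]
For large $p$ the right side is negative, which is a contradiction.
\end{proof}

Put $\nu=\frac12\min\{1,\gamma+2\}$ and $\Gamma(t)=(t(1-t))^{-\nu}$. Then $\kappa\Gamma\in L^1(0,1)$. Let $\lambda(t,x,v)$ be the least eigenvalue of $\sa=\chi\bar a[g]$.

\begin{proposition}\label{p.key}
There is $q=q(\gamma)\ge\gamma+4$ such that, under \eqref{e.boot} and for all large $j$,
\[
|\partial^\beta\sa|\le C\Gamma(t)+C\jap v^q\lambda^{1/2}\qquad(1\le|\beta|\le2,\ 0<t\le t_0).
\]
\end{proposition}
\begin{proof}
We always have $|\partial^\beta\sa|\le C\chi\jap v^{\gamma+2}$. Put $\sigma=\jap v^{-(\gamma+2)/\nu}$. This crude bound is at most $C\Gamma$ if $\sigma>\sigma_0$, if $t\notin[\sigma,1-\sigma]$, or if $\jap v\ge j^{\gamma+3}$. In the remaining cases $e^{-j}\le\sigma^{p+2}$ for large $j$.

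Suppose first that $f(t,x,\cdot)\le\sigma^p$. By Lemma~\ref{l.fill}, \eqref{e.lip} and \eqref{e.boot}, we have $|\partial^\alpha g(t,x,v_*)|\le C\sigma^{1/2}\jap{v_*}^{-m_1/2}$ for $|\alpha|\le2$. Thus $|\partial^\beta\sa|\le C\sigma^{1/2}\jap v^{\gamma+2}\le C$.

Otherwise $g(t,x,\cdot)\ge\sigma^p/4$ on a ball of radius $c\sigma^p$ inside $B_{2\sigma^{-p}}$. Since $\chi\ge\jap v^{-\gamma-3}$, it follows that $\lambda\ge c\jap v^{-C}$. The crude bound is then at most $C\jap v^q\lambda^{1/2}$ for a suitable $q$.
\end{proof}

\section{Energy estimates}\label{s.energy}
Let $\ell\ge\ell_0:=8q+m_1$, where we may assume $m_1\ge2\gamma+20$. For $0\le i\le8$ put $W_i=\jap v^{2(\ell-qi)}$ and
\[
\mathcal E_i=\sum_{|\alpha|=i}\iint W_i|\partial^\alpha f|^2,\qquad\mathcal D_i=\sum_{|\alpha|=i}\iint W_i\,\sa(\nabla_v\partial^\alpha f,\nabla_v\partial^\alpha f).
\]
Let $\mathcal E=\sum_i\mathcal E_i$ and $\mathcal D_{-1}=0$. By Sobolev embedding in $\R^6$, there is $c_1>0$ such that $\mathcal E\le c_1$ implies \eqref{e.boot}.

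\begin{proposition}\label{p.energy}
If $\mathcal E\le c_1$ on $[0,t_0]$ and $j$ is large, then $\mathcal E'\le C(1+\kappa\Gamma)\mathcal E$ on $(0,t_0]$.
\end{proposition}
\begin{proof}
Let $|\alpha|=i$ and $u=\partial^\alpha f$. Apply $\partial^\alpha$ to \eqref{e.approx}, multiply by $W_iu$ and integrate. The commutator with $\T$ has order $i$ and contributes at most $C\mathcal E_i$. The other terms carry a factor $\kappa$. We sort them by the number $|\beta|$ of derivatives on the coefficient.

\step{Case 1: $\beta=0$.} Two integrations by parts and \eqref{e.povzner} give
\[
\iint W_iu\,\chi Q(g,u)\le-\iint W_i\,\sa(\nabla_vu,\nabla_vu)+C\mathcal E_i .
\]

\step{Case 2: one or two derivatives on $\sa$.} For $|\beta|=1$ write $u=\partial u'$. As in \cite{Luk,Ch20}, we integrate by parts in $v$ and then in $\partial$:
\[
\iint W_iu\,\partial\sa:D_v^2u'=\frac12\iint\partial(W_i\partial\sa)(\nabla_vu',\nabla_vu')-\iint u\,\big(\nabla_v\cdot(W_i\partial\sa)\big)\cdot\nabla_vu' .
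\]
These terms, and those with $|\beta|=2$, are bounded by
\[
C\iint W_i\big(|\nabla\sa|+|\nabla^2\sa|\big)\,|\nabla^if|\,|\nabla_v\nabla^{i-1}f|,\qquad\nabla=\nabla_{x,v}.
\]
By Proposition~\ref{p.key} and $W_{i-1}=\jap v^{2q}W_i$, this is at most $C\Gamma\mathcal E_i+C\mathcal E_i^{1/2}\mathcal D_{i-1}^{1/2}$.

\step{Case 3: $|\beta|\ge3$ on $\sa$, or $|\beta|\ge1$ on $\chi\bar c$.} The factor containing $f$ now has order at most $i-1$, so it can carry an extra weight $\jap v^q$.
\begin{itemize}
\item If $|\beta|\le4$, the coefficient is $O(\jap v^{\gamma+2})$ by \eqref{e.boot}.
\item If $|\beta|\ge5$ on $\sa$, bound $\jap v^{-q}\partial^\beta\sa$ in $L^2_xL^\infty_v$. The other factor has order at most $i-3$. We bound it in $L^\infty_xL^2_v$ at the cost of two derivatives.
\item If $|\beta|\ge5$ on $\chi\bar c$, bound $\jap v^{-q}\partial^\beta(\chi\bar c)$ in $L^2_{x,v}$ by Young's inequality. The other factor has order at most $i-5$. We bound it in $L^\infty_{x,v}$ at the cost of four derivatives.
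\end{itemize}
The weighted norms of $g$ used here are at most $C\sup_{[0,t_0]}\mathcal E^{1/2}\le C$. So all these terms are at most $C\mathcal E$.

Altogether, $\frac12\mathcal E_i'+\kappa\mathcal D_i\le C(1+\kappa\Gamma)\mathcal E+\kappa\mathcal D_{i-1}$. Sum over $i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.wp}]
We have $\mathcal E(0)\le C\eps^2$. Proposition~\ref{p.energy}, Gr\"onwall's lemma and continuity in time give $\mathcal E\le C\eps^2<c_1$ on $[0,1)$, uniformly in $j$. The limit from Proposition~\ref{p.comp} inherits this bound. It is therefore regular, and it is unique by Lemma~\ref{l.ws}. By Section~\ref{s.notation}, $\mathcal E^{1/2}$ is equivalent to the $E$ norm. Finally $|\partial_tf^\sharp|\le C\eps^2\kappa$ and $\int_t^1\kappa=(1-t)^{2+\gamma}/(2+\gamma)$. This is the stated rate in the original time.
\end{proof}

\begin{remark}\label{r.rate}
The function $Q(f,f)$ is continuous up to $t=1$. Hence $(1-t)^{-2-\gamma}(f_\infty^\sharp-f^\sharp(t))$ tends to $(2+\gamma)^{-1}Q(f,f)^\sharp|_{t=1}$. Let the datum be $\eps F$ with $0\le F\in C_c^\infty$, $F\not\equiv0$. Then $f(1)=\eps F(x-v,v)+O(\eps^2)$ in a weighted $C^2$ norm. A compactly supported function is not a Maxwellian, so the limit is non-zero for small $\eps$.
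\end{remark}

\begin{proof}[Proof of Theorem~\ref{t.sharp}(i)]
We use Ole\u\i nik's version of Bernstein's method \cite[\S3.2]{SV}, with a decreasing exponential weight as in \cite{Ch20}. Let $\eps$ be the norm of the datum. As a bootstrap assumption, let $|\partial^\alpha f|\le N\jap v^{-10}$ for $|\alpha|\le2$. Since $\gamma\le1$, for $|\alpha|\le2$ we have
\[
|\partial^\alpha\sa|\le CN\jap v^{3-|\alpha_v|},\qquad|\partial^\alpha(\chi\bar c)|\le CN\jap v,\qquad\sa(v,v)\le CN\jap v^3 .
\]
Here $\alpha=(\alpha_x,\alpha_v)$. A function $\phi\ge0$ on $[-R,R]$ satisfies $\phi'(0)^2\le C\phi(0)(\sup|\phi''|+R^{-2}\phi(0))$. Apply this to $\sa(e,e)$ for each eigenvector $e$ of a symmetric matrix $S$. We obtain
\begin{equation}\label{e.ole}
|\partial^\beta\sa:S|^2\le CN\jap v^{3-2|\beta_v|}\operatorname{tr}(S\sa S),\qquad|\beta|=1 .
\end{equation}
For $0<\eta\le1$ define
\[
d(t)=d_0-\frac{d_0}4\Big(t+\frac{\int_0^t\kappa}{\int_0^1\kappa}\Big),\qquad\omega_\alpha=e^{-d(t)\jap v}(\eta\jap v)^{|\alpha_x|},\qquad P=\sum_{|\alpha|\le2}\Big(\frac{\partial^\alpha f}{\omega_\alpha}\Big)^2 .
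\]
We compute $(\T-\A:D_v^2)P$. It contains the good terms $2d'\jap vP$ and $-2\kappa D$, where $D=\sum_\alpha\omega_\alpha^{-2}\sa(\nabla_v\partial^\alpha f,\nabla_v\partial^\alpha f)$. The remaining terms are bounded as follows.
\begin{itemize}
\item The transport commutator is at most $C\eta\jap vP$.
\item By \eqref{e.ole}, the terms with one derivative on $\sa$ are at most $\kappa(D+C_\eta N\jap vP)$.
\item The terms with $v$-derivatives on the weights are also at most $\kappa(D+CN\jap vP)$. Here we use the bound on $\sa(v,v)$ and $D^2\jap v\ge0$.
\item All other terms are at most $C_\eta\kappa N\jap vP$.
\end{itemize}
Thus $(\T-\A:D_v^2)P\le(2d'+C\eta+C_\eta N\kappa)\jap vP$. This is non-positive if we choose first $\eta$ and then $N$ small. By the maximum principle, $P\le C_\eta\eps^2$. Since $d\ge d_0/2$, this improves the bootstrap assumption for small $\eps$. The limit solution is regular by Proposition~\ref{p.comp}, and unique by Lemma~\ref{l.ws}.
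\end{proof}

\section{Non-uniqueness}\label{s.non}
The change of variables is linear at $t=0$, so it suffices to treat \eqref{e.main}. In this section $\A=\kappa\bar a[f]$, $x=(x_1,x')$ and $v=(v_1,v')$. We identify $\R^2$ with $\{0\}\times\R^2$.

\subsection{The data}
Fix $b\ge300$ with $(b-1)(\gamma+2)\ge301$. Then fix $b'$ with $(1-\mu)b'\ge2b+\gamma+126$. For $s=s_n=2^{-n}$ put
\begin{gather*}
\tau=s^{100},\qquad r=s^{102},\qquad\theta=s^b,\qquad A=s^{b'},\qquad\Lambda=s^{\gamma+2}A\theta^2\tau,\\
M=\Lambda s^{-1},\qquad L=\Lambda s^9,\qquad K=\Lambda s^{20},\qquad\Theta=\Lambda s^{22},\qquad h=\Lambda s^{23}.
\end{gather*}
All these depend on $n$, and we omit the index $n$ when possible. The choices give
\begin{equation}\label{e.par}
M\le s^{100}\theta,\qquad\theta\le s^{100}r,\qquad A\theta^{\gamma+4}M\le\Lambda^2s^{200},\qquad Ah^{-\mu}\le s .
\end{equation}
We use only $n\ge n_0$, with $n_0$ large. Constants may depend on $\gamma,m,b,b'$, but not on $n$, $n_0$ or the index $N$ below. In particular, parameters with indices $n$ and $n+1$ are comparable. We write $O(s^\infty)$ for a quantity that is $O(s^k)$ for every $k$.

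Let $\xi_n(t)=(3st-2s^2,\,7s^2t-6s^3)\in\R^2$, and let $u_n=(3s,7s^2)$ be its velocity. This line meets the curve $(t^2,t^3)$ at $t=s$ and $t=2s$. With $z_n=u_n-u_{n+1}$ we have
\begin{equation}\label{e.geo}
\xi_n(t)-\xi_{n+1}(t)=(t-s)z_n,\qquad|\xi_n(t)-\xi_k(t)|\ge cs^3\quad(k\ge n+2).
\end{equation}
For the second bound, let $(\Delta_2,\Delta_3)=\xi_n-\xi_k$ and note that
\[
3\Delta_3-7(s+s_k)\Delta_2=-2(s-s_k)(2s-s_k)(s-2s_k).
\]
Both $|z_n|$ and the angle between $z_n$ and $z_{n+1}$ are comparable to $s$. Let $J_n=[s_n-\tau_n,s_n+\tau_n]$, and write $J_{n-1}=[t_n^-,t_n^+]$. Beam $n$ passes beam $n+1$ during $J_n$, and beam $n-1$ during $J_{n-1}$.

Let $d_n=\sum_{k>n}\Theta_k$. To beam $n$ we attach the invariants of free transport
\[
p=x_1-d_n-(t-s)v_1,\qquad y=x'-tv'-\xi_n(0),\qquad w=v'-u_n .
\]
Let $0\le\zeta\le1$ be a smooth radial cutoff, equal to $1$ on the ball of radius $1/2$ and supported in the unit ball. Let $\psi(\lambda)=(1-|\lambda+1|)_+$. Define
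\[
F_n=A\,\Xi\,\psi(v_1/L),\qquad\Xi=\zeta(p/h)\,\zeta(y/r)\,\zeta(w/\theta),\qquad\fin=\sum_{n\ge n_0}F_n|_{t=0}.
\]
By \eqref{e.par}, $\|F_n(0)\|_{C^\mu}\le CAh^{-\mu}\le Cs$. So $\fin$ is compactly supported, and is as small in $C^\mu$ as we wish.

For $N>n_0$, let $f^{N,-}$ be a solution from Theorem~\ref{t.exist} with datum $\sum_{n=n_0}^NF_n(0)$. Define $f^{N,+}$ in the same way, but with $\psi$ replaced by $\zeta$ in $F_N$. Both data converge uniformly to $\fin$. Until Section~\ref{s.alt}, $f$ is either of these solutions and $n_0\le n\le N$.

\subsection{Confinement of the beams}
For $j\le n$ define the tubes
\[
\Omega_n^j=\{(t,x,v):|v-u_n|<3\theta_j,\ |x-tv-\xi_n(0)|<3r_j\},\qquad\Omega_n=\Omega_n^n .
\]
On $\Omega_n^j$ we have $|x-\xi_n(t)|\le4r_j$. Let $f_n=f1_{\Omega_n}$ for $n_0\le n\le N$, and $f_n=0$ for other $n$.

\begin{lemma}\label{l.conf}
Let $t\le t_n^+$. Then $f=O(s^\infty)$ on the lateral boundary of $\Omega_n$. In $\Omega_n$ we have $f\le CA$ and
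\begin{equation}\label{e.dec}
\A=\kappa\,\bar a\big[f_n+1_{J_n}f_{n+1}+1_{J_{n-1}}f_{n-1}\big]+O(s^\infty).
\end{equation}
\end{lemma}
\begin{proof}
We make the bootstrap assumption that $|\A|\le\theta_j^2$ on $\overline{\Omega_n^j}\cap\{t\le4s_j\}$, for all $n_0\le j\le n\le N$. These are finitely many conditions on compact sets, and $\A$ is continuous.

Fix $j$, and let $i=\min\{n,j\}$. Choose $0\le\Phi_n\le1$ supported in $\Omega_n^i$ and equal to $1$ on the support of $F_n$, with $\T\Phi_n=0$ and $|\nabla_v\Phi_n|^2+|D_v^2\Phi_n|\le C\theta_i^{-2}$. By \eqref{e.barrier} and the assumption, for $\lambda\ge1$ the function
\[
CA_n\jap v^{-m}\exp\big(\lambda(\Phi_n-1)+C\lambda^2t\big)
\]
is a supersolution of $\mathcal P$ for $t\le4s_j$. It dominates $F_n$ at $t=0$. Sum over $n$, apply Lemma~\ref{l.comp}(i), and take $\lambda=t^{-1/2}$ at the final time. This gives
\begin{equation}\label{e.conf}
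f\le C\sum_kA_k1_{\Omega_k^{\min\{k,j\}}}+Ce^{-1/\sqrt t}\jap v^{-m}\qquad(t\le4s_j).
\end{equation}
Consider a point of $\overline{\Omega_n^j}$. By \eqref{e.geo}, the tubes with $k\le j-2$ contain no point with the same $(t,x)$. The other terms of \eqref{e.conf} give $|\A|\le C\theta_j^3\le\frac12\theta_j^2$. This closes the bootstrap. The same bound holds at $t=0$ directly.

The tubes in \eqref{e.conf} have disjoint closures in velocity. So \eqref{e.conf} with $j=n$ gives the two bounds on $f$. For \eqref{e.dec}, take $j=\min\{n+1,N\}$ if $t\in J_n$ and $j=n$ otherwise. Then use \eqref{e.geo} and $\tau|z_n|\gg r$.
\end{proof}

We now use stochastic characteristics. From $(t,x,v)\in\Omega_n$, run a path $(X,V)$ backward in time. Here $X$ moves with velocity $V$, and $V$ is a continuous martingale with covariance rate $2\A$. Such a process exists because $\A$ is continuous \cite{SV}. We stop it at a chosen earlier time, or when it leaves $\Omega_n$. The quantities $p,y,w$ along the path are martingales too.

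It\^o's formula applies to $f$, as one sees by mollifying at scale $\eta$ in $(t,x)$ and $\eta^2$ in $v$. Since $0\le\cc\le C$ on $\Omega_n$, for $t\le t_n^+$ we get
\[
f(t,x,v)=(1+O(s))\,\E f(\text{endpoint}).
\]
Paths that exit contribute $O(s^\infty)$, by Lemma~\ref{l.conf}. If the chosen time is $0$, we may therefore replace $f(\text{endpoint})$ by $F_n(\text{endpoint})$, up to $O(s^\infty)$.

We say that an event holds \emph{w.o.p.} (with overwhelming probability) if its complement has probability $O(s^\infty)$. By the exponential martingale inequality, a martingale with quadratic variation at most $\Sigma^2$ moves by at most $s^{-1/10}\Sigma$ w.o.p.

\begin{lemma}\label{l.thin}
For $t\le t_n^+$ we have $f_n=O(s^\infty)$ where $|v_1|\ge M$, and on $\Omega_n$
\begin{equation}\label{e.Abound}
|\bar a[f_n]|\le C\Lambda^2s^{200},\qquad|\A|\le C\Lambda^2s^{200}+C\Lambda M\tau^{-1}1_{J_n\cup J_{n-1}} .
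\end{equation}
For $t\le t_n^-$ we have $f_n=O(s^\infty)$ where $|p|\ge2h$, and on $\Omega_n$
\begin{equation}\label{e.rep}
f=(1+O(s))\,A\,\Xi\;\E\psi(V_1/L)+O(As^{70}).
\end{equation}
Here $V_1$ is taken at the endpoint of the path run to time $0$. For the last beam of $f^{N,+}$, read $\zeta$ for $\psi$.
\end{lemma}
\begin{proof}
Assume as a bootstrap that $\int_0^{\min\{t,t_n^+\}}\sup_{\Omega_n}|\A|\le M^2s^{1/2}$ for all $n$. Then $V$ moves by at most $M/2$ w.o.p. Since $F_n$ is supported in $|v_1|\le2L$, the first claim follows. Hence $\int f_n\,dv\le CA\theta^2M$. Relative velocities are $O(\theta)$ within one tube and $O(s)$ between neighbouring tubes. So \eqref{e.dec} and \eqref{e.par} give \eqref{e.Abound}. Its time integral is at most $C\Lambda M=CM^2s$, which closes the bootstrap.

Let $t\le t_n^-$. The increment of $p$ is $-(t'-s)\,dV_1$, and $|t'-s|\le\tau$ on $J_n$. By \eqref{e.Abound}, $p$ moves by at most $\Lambda s^{99}=s^{76}h$ w.o.p. Also $y$ and $w$ move by at most $M$. So $\Xi$ changes by $O(s^{70})$ w.o.p., and the remaining claims follow.
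\end{proof}

\subsection{One encounter}
We need a comparison with Gaussians.

\begin{lemma}\label{l.gauss}
Let $Z$ be a continuous martingale on $[0,T]$ with $Z_0=z$ and $d\langle Z\rangle=2\mathsf k\,dt$. Assume $|\mathsf k-\alpha|\le\eta\alpha+\varsigma$, where $\alpha(t)\ge0$ is deterministic, $0\le\eta\le\frac12$ and $0\le\varsigma T\le D_0$. Put
\[
\alpha^\pm=\big((1\pm\eta)\alpha\pm\varsigma\big)_+,\qquad D^\pm=D_0+\int_0^T\alpha^\pm,\qquad\beta^\pm=\frac{1\mp\eta}{2(1\pm\eta)} .
\]
Then, with absolute constants $c$ and $C$,
\[
c\,(D_0/D^-)^{\beta^-}e^{-z^2/4D^-}\le\E e^{-Z_T^2/4D_0}\le C\,(D_0/D^+)^{\beta^+}e^{-z^2/4D^+}.
\]
\end{lemma}
\begin{proof}
Let $D(t)=D_0+\int_t^T\alpha^\pm$ and $U=(D_0/D)^{\beta^\pm}e^{-Z^2/4D}$. The drift of $U$ is
\[
U\Big(\frac{\beta^\pm\alpha^\pm-\mathsf k/2}D+(\mathsf k-\alpha^\pm)\frac{Z^2}{4D^2}\Big).
\]
For the sign $+$ it is at most $\varsigma U/D_0$. For the sign $-$ it is at least $-2\varsigma U/D_0$. Apply Gr\"onwall's lemma.
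\end{proof}

Let $n<N$. Consider a path from $(t,x,v)\in\Omega_{n+1}$, with $t\in J_n$ and $|v_1|\le M_{n+1}$. Run it back to $t_{n+1}^-$, the left end of $J_n$. By \eqref{e.Abound}, w.o.p. it satisfies
\begin{equation}\label{e.line}
X_1=x_1+O(\tau M),\qquad X'=x'-(t-t')u_{n+1}+O(\tau\theta)
\end{equation}
at all times $t'$ before it stops. Put
\[
l=t_{n+1}^--s_{n+1}=(1+o(1))s_{n+1},\qquad v_\circ=(x_1-d_{n+1})/l .
\]
If the path does not exit, then at its endpoint, w.o.p.,
\begin{equation}\label{e.slit}
p_{n+1}=l\,(v_\circ-V_1)+O(s^{70}h).
\end{equation}
Recall that $h_{n+1}=s_{n+1}\Theta_{n+1}$ and $d_n-d_{n+1}=\Theta_{n+1}$. In particular,
\begin{equation}\label{e.vo}
v_\circ=(1+o(1))\,\Theta_{n+1}/s_{n+1}\qquad\text{if }|x_1-d_n|\le4h_n .
\end{equation}

\begin{lemma}\label{l.enc}
For $n\le N$ we have
\begin{equation}\label{e.kick}
\int_0^{t_n^-}\sup_{\Omega_n}|\A|\,dt\le L^2s^2 .
\end{equation}
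Let $n<N$, $t\in J_n$, $|x_1-d_n|\le4h_n$, $|x'-\xi_{n+1}(t)|\le r_{n+1}$ and $|v'-u_{n+1}|\le\theta_{n+1}$. Then the paths above satisfy
\begin{equation}\label{e.low}
\int_{|v_1|\le M_{n+1}}\PP\big(|V_1-v_\circ|\le\Theta_{n+1}/4\big)\,dv_1\ge c\,\Theta s .
\end{equation}
\end{lemma}
\begin{proof}
Outside $J_n$ the integral in \eqref{e.kick} is $O(\Lambda^2s^{200})$. For $n=N$ the same is true inside $J_n$. Let $n<N$, and assume as a bootstrap that \eqref{e.kick} holds up to some time in $J_n$.

\step{Step 1: the density of beam $n$.} On paths in $\Omega_n$, $V_1$ moves by at most $Ls^{9/10}$ w.o.p. Hence $\E\psi(V_1/L)=\psi(v_1/L)+O(s^{1/2})$, and $f_n=O(s^\infty)$ for $|v_1|\ge3L$. For $t\in J_n$ and $|v_1|\le3L$ we have $p=x_1-d_n+O(\tau L)$ and $y=x'-\xi_n(t)+O(\theta)$. Integrating \eqref{e.rep} in $v$ gives
\[
\int f_n\,dv=(1+O(s^{1/2}))\rho+O(s^{70}A\theta^2L),\qquad\rho=c_0A\theta^2L\,\zeta\Big(\frac{x_1-d_n}h\Big)\zeta\Big(\frac{x'-\xi_n(t)}r\Big),
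\]
where $c_0=\int_\R\psi\int_{\R^2}\zeta$.

\step{Step 2: its effect on beam $n+1$.} For $v$ and $v_*$ in the two tubes, $\kappa\,a_{11}(v-v_*)=(1+O(s))|z_n|^{\gamma+2}$. Use \eqref{e.dec}, \eqref{e.Abound} and \eqref{e.line}. Along the path in $\Omega_{n+1}$, w.o.p.,
\[
\A_{11}=(1+O(s^{1/2}))\,\alpha(t')+O(s^{70}\Lambda L/\tau),\qquad\alpha(t')=|z_n|^{\gamma+2}\rho\big(t',x-(t-t')u_{n+1}\big).
\]
The function $\alpha$ is deterministic and independent of $v$, and $\int\alpha\le C\Lambda L$. The additive error integrates to $O(\Lambda^2s^{79})$, which is less than $\Theta^2s^2$.

If the path exits or this formula fails, continue $V_1$ from that time with rate $2\alpha$. Lemma~\ref{l.gauss} then applies to $Z=V_1-v_\circ$, with $\eta=O(s^{1/2})$ and with $D_0=\Theta^2$ or $D_0=\Theta^2s^2$. Since $\eta\log(D^+/D_0)=o(1)$, both bounds of that lemma have integral in $z$ comparable to $\sqrt{D_0}$.

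\step{Step 3: the density of beam $n+1$.} By Lemma~\ref{l.thin} and \eqref{e.slit},
\[
f_{n+1}(t,x,v)\le CA\,\PP(|Z|\le3\Theta_{n+1})+O(s^\infty).
\]
The upper bound with $D_0=\Theta^2$ gives $\int f_{n+1}\,dv\le CA\theta^2\Theta$, for all $x$. By \eqref{e.dec}, the integral in \eqref{e.kick} is then at most $C\Lambda\Theta=CL^2s^4$. This closes the bootstrap.

For \eqref{e.low}, the path stays in $\Omega_{n+1}$ w.o.p. Take $D_0=\Theta^2s^2$. Then $e^{-Z^2/4D_0}\le1_{\{|Z|\le\Theta_{n+1}/4\}}+O(s^\infty)$. Since $|v_\circ|+\sqrt{D^-}=o(M)$, the range $|v_1|\le M_{n+1}$ contains most of the mass of the lower Gaussian. This proves \eqref{e.low}.
\end{proof}

\subsection{The two alternatives}\label{s.alt}
\begin{proposition}\label{p.off}
For $f=f^{N,-}$ and $n_0\le n\le N$, we have $f_n\le As^{300}$ on $\{t=t_n^-,\ v_1\ge\Theta\}$.
\end{proposition}
\begin{proof}
We use downward induction on $n$. We first claim that
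\begin{equation}\label{e.quiet}
\int_{J_n}\sup_{\Omega_n\cap\{|x_1-d_n|\le4h\}}|\A|\,dt\le C\Lambda^2s^{200}.
\end{equation}
For $n=N$ this follows from \eqref{e.dec} and \eqref{e.Abound}. Let $n<N$, $t\in J_n$ and $|x_1-d_n|\le4h$. By \eqref{e.slit} and \eqref{e.vo}, w.o.p. an endpoint at time $t_{n+1}^-$ has either $|p_{n+1}|\ge2h_{n+1}$ or $V_1\ge\Theta_{n+1}$. Lemma~\ref{l.thin} and the induction hypothesis give $f_{n+1}(t,x,\cdot)\le CAs^{300}$. Its contribution to \eqref{e.quiet} is $O(\Lambda Ms^{300})$. This proves the claim.

Now start in $\Omega_n$ at time $t_n^-$, with $v_1\ge\Theta$. By Lemma~\ref{l.thin} we may assume $|p|\le2h$ and $v_1\le M$. W.o.p. the path stays in $\{|x_1-d_n|\le4h\}$ during $J_n$. By \eqref{e.quiet} and \eqref{e.Abound}, $V_1$ then moves by at most $\Lambda s^{99}<\Theta$. So it ends with $V_1>0$, where $F_n=0$. Thus $f_n=O(s^\infty)$, with constants independent of $n$ and $N$. This is less than $As^{300}$.
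\end{proof}

Define the strip $S_n=\{y\in\R^2:|y|\le r/2,\ \operatorname{dist}(y,\R z_n)\le rs^2\}$.

\begin{proposition}\label{p.on}
For $f=f^{N,+}$ and $n_0\le n\le N$, we have $f\ge As^{12}$ on
\[
G_n=\{t=t_n^-,\ |p|\le h/2,\ y\in S_n,\ |w|\le\theta/2,\ |v_1|\le K\}.
\]
\end{proposition}
\begin{proof}
For $n=N$ this follows from \eqref{e.rep} and \eqref{e.kick}, because $\zeta=1$ near $0$. Assume the claim for $n+1$.

\step{Step 1: beam $n+1$ reaches beam $n$.} Suppose that
\begin{equation}\label{e.region}
t\in J_n,\qquad|x_1-d_n|\le4h_n,\qquad x'-\xi_{n+1}(t)\in\tfrac12S_{n+1}.
\end{equation}
Let $|v'-u_{n+1}|\le\theta_{n+1}/4$ and $|v_1|\le M_{n+1}$. By \eqref{e.line}, \eqref{e.slit} and \eqref{e.vo}, w.o.p. a path that ends with $|V_1-v_\circ|\le\Theta_{n+1}/4$ ends in $G_{n+1}$. So \eqref{e.low} gives $\int f_{n+1}\,dv\ge cAs^{12}\theta^2\Theta s$. Hence $\A_{11}\ge c\Lambda\Theta s^{13}/\tau$ at all points of $\Omega_n$ that satisfy \eqref{e.region}.

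\step{Step 2: beam $n$ is scattered.} Consider a path from a point of $G_n$. W.o.p. it stays in $\Omega_n$, and during $J_n$ it satisfies
\[
|X_1-d_n|\le4h,\qquad X'-\xi_{n+1}(t')=y+(t'-s)z_n+O(\theta).
\]
The line $y+\R z_n$ passes within $rs^2$ of the origin, and its angle with $\R z_{n+1}$ is comparable to $s$. So it crosses $\R z_{n+1}$ at distance $O(rs)$ from the origin. This happens at a time $t'=s+O(r/s)$, well inside $J_n$. The path therefore satisfies \eqref{e.region} for a time at least $crs^2/|z_n|\ge c\tau s^3$. Thus, w.o.p.,
\[
\langle V_1\rangle\ge c\Lambda\Theta s^{16}=c\Lambda^2s^{38}\ge K^2 .
\]
Write $V_1=v_1+B_{\langle V_1\rangle}$ with $B$ a Brownian motion. By convexity and optional stopping,
\[
\E(-V_1)_+\ge\E\big(-v_1-B_{\min\{\langle V_1\rangle,K^2\}}\big)_+\ge\E(-K-B_{K^2})_+-O(s^\infty)\ge cK .
\]
By \eqref{e.kick}, $|V_1|\le L$ w.o.p., and there $\psi(V_1/L)=(-V_1)_+/L$. Now \eqref{e.rep} gives $f\ge cAK/L=cAs^{11}\ge As^{12}$ on $G_n$.
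\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.sharp}(ii)]
By Proposition~\ref{p.comp}, subsequences of $f^{N,\pm}$ converge to regular solutions $f^\pm$ with datum $\fin$. They are positive for $t>0$, and the convergence is locally uniform there. Take $n=n_0$, and consider the point with $t=t_n^-$, $p=0$, $y=w=0$ and $v_1=K$. Propositions~\ref{p.off} and~\ref{p.on} give $f^-\le As^{300}<As^{12}\le f^+$ at this point.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.local}]
Do not change variables, and divide $f$ by a large constant $\kappa_0$. This gives \eqref{e.main} with $\kappa\equiv\kappa_0$ and small data. The bound \eqref{e.unif} holds for a short time. Sections~\ref{s.boot} and~\ref{s.energy} apply with the same $m_1,p,q$, and with $\sigma_0$ and the constants depending on $\kappa_0$. Proposition~\ref{p.energy} therefore closes on a short interval, and Lemma~\ref{l.ws} gives uniqueness. The present section used only that $\kappa=1+O(t)$, so it also applies with $\kappa\equiv1$.
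\end{proof}

\end{document}
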